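\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newcommand{\ii}{{\rm i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{{\rm Prob}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}
\title{\bf Heisenberg Chain with a Localized Source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a semi-infinite isotropic Heisenberg chain, initially polarized, with a Lindblad source acting on the boundary spin. Free fermions fed by such a source accumulate at a constant rate. We prove that the interaction destroys this law at every input rate: the average number of injected particles lies between multiples of $t^{1/3}$ and $t^{1/2-\alpha}$, where $\alpha>0$ is a universal constant. The growth is therefore slower than in the classical exclusion process, and the diffusive law recently reported in simulations cannot persist. The proof rests on a family of bounded observables whose time derivatives are exact sums of squares.
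\end{abstract}

\section{Introduction}

A reservoir attached to one site of an empty lattice probes transport far from equilibrium. It can add a particle only after the previous one has moved away, so the total number of particles records how efficiently the lattice clears the neighborhood of the source.

For classical particles with exclusion, diffusion limits this clearing, and in one dimension the average number $N(t)$ grows as $\sqrt t$ \cite{SEP}. Krapivsky, Mallick and Sels \cite{KMS} solved the quantum problem for free fermions and found
\begin{equation}
\label{free}
N(t)\simeq C_d(\Gamma)\,t
\end{equation}
in every dimension $d$, with a rate $C_d$ that vanishes as $1/\Gamma$ when the input rate $\Gamma$ is large. Their reduction to a one-body problem also gives linear growth on a half-line. The non-interacting theory has since been extended to hydrodynamic profiles \cite{Alba} and to counting statistics \cite{AK}.

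Much less is known with interactions, because the equations for the correlators do not close. The isotropic Heisenberg (XXX) chain with a source was proposed as an open problem in \cite{KMS}. Exact steady states are known for finite driven chains \cite{Prosen,PP}, but they do not describe the filling process. Bu\v{c}a, Booker, Medenjak and Jaksch \cite{Buca} obtained the Liouvillian spectrum of the XXZ chain with one boundary sink, which is a source after spin reversal. Their simulations show linear growth for anisotropy $\Delta<1$ and logarithmic growth for $\Delta>1$. At the isotropic point, simulations of up to 80 spins by Ganguly, Poletti and Agarwalla \cite{GPA} indicate a late-time law $N\propto\sqrt t$. We know of no earlier proof that the growth is even sublinear.

Here we treat the XXX chain with the source at its end, which is the geometry of \cite{Buca,GPA}. We prove that the growth is strictly subdiffusive for every $\Gamma$, and that it is at least as fast as $t^{1/3}$. The two bounds do not match. We expect the lower one to give the true exponent.

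Section~\ref{sec:model} defines the model and states the results. In section~\ref{sec:mono} we construct the monotone observables on which the proofs rely. Sections~\ref{sec:lower} and~\ref{sec:upper} contain the two bounds, and section~\ref{sec:disc} discusses the conjectured growth law. Two calculations are deferred to the appendices.

\section{The model and the main results}
\label{sec:model}

Spins $1/2$ occupy the sites $x=1,2,\ldots$ and initially point down. An up spin is called a particle, and $n_x$ is the occupation number. The density matrix obeys
\begin{equation}
\partial_t\rho=-\ii[H,\rho]+2L\rho L^\dagger-\{L^\dagger L,\rho\},
\qquad L=\sqrt\Gamma\,\sigma_1^+,
\qquad H=\sum_{x\ge1}(1-P_{x,x+1})
\end{equation}
where $P_{x,x+1}$ exchanges two spins. The sign of $H$ is immaterial, as complex conjugation shows. The Jordan--Wigner transformation turns this model into fermions with a source and a nearest-neighbor interaction. Observables evolve with the generator
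\begin{equation}
\cL O=\ii[H,O]+\Gamma\big(2\sigma_1^-O\sigma_1^+-\{1-n_1,O\}\big)
\end{equation}

We use the standard representation by quantum trajectories \cite{BB}. A normalized state $\psi_t$ evolves with $H-\ii\Gamma(1-n_1)$ and jumps to $\sigma_1^+\psi_t/\|\sigma_1^+\psi_t\|$ at rate $2\Gamma\|\sigma_1^+\psi_t\|^2$. This is a Markov process, and $\langle O\rangle_{\psi_t}-\int_0^t\langle\cL O\rangle_{\psi_s}ds$ is a martingale when $O$ and $\cL O$ are bounded. The number of jumps $\cN(t)$ is the number of particles, and $N(t)=\E\,\cN(t)$.

Our main result is the following. {\it There is a constant $\alpha>0$, independent of $\Gamma$, such that for every $\Gamma>0$ and all sufficiently large $t$}
\begin{equation}
\label{main}
\frac1{20}\left(\frac t\Gamma\right)^{1/3}\le N(t)\le t^{1/2-\alpha}
\end{equation}
{\it Moreover, with probability one, $\cN(t)\le t^{1/2-\alpha}$ for all sufficiently large $t$.}

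Thus the growth rate in \eqref{free} is zero for the interacting chain, however weak the source. The operator $-H$ generates the symmetric exclusion process, so \eqref{main} also shows that this Hamiltonian clears the source more slowly in real time than in imaginary time. The value of $\alpha$ given by the proof is very small, and we do not optimize it.

The lower bound follows from an explicit estimate. Put $\ell=1/\Gamma$ and $m=\max(2,\ell)$. For every integer $M\ge m$,
\begin{equation}
\label{low}
\Prob[\cN(t)\le M]\le \frac{640\,\Gamma M^3}{t}
\end{equation}

\section{A family of monotone observables}
\label{sec:mono}

\subsection{Construction}

We send an auxiliary spin through the chain toward the source and examine it as it exits. Fix an integer $M\ge1$ and a number $0<\delta\le1/2$. The auxiliary spin $\bf S$ has magnitude $M-\frac12$ and lowest state $|\!\Downarrow\rangle$. Set
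\begin{equation}
u=\delta-\ii\ell,\qquad b=M+\delta,\qquad K=|u+M|^2=b^2+\ell^2
\end{equation}
and introduce the usual Lax operator
\begin{equation}
\Lambda_x=\frac{u+R_x}{u+M},\qquad R_x=\tfrac12+{\bf S}\cdot\boldsymbol{\sigma}_x
\end{equation}
Since $R_x$ has eigenvalues $\pm M$, we have $\|\Lambda_x\|\le1$. Define
\begin{equation}
W\psi=\Lambda_1\Lambda_2\cdots\big(|\!\Downarrow\rangle\otimes\psi\big),\qquad
W'\psi=\Lambda_2\Lambda_3\cdots\big(|\!\Downarrow\rangle\otimes\psi\big)
\end{equation}
Factors to the right of all particles act trivially, so both maps are well defined contractions. Products of Lax operators also underlie the steady states of \cite{Prosen,PP}. Here they serve to build a Lyapunov function.

Let $f$ be the odd function of $S^z$ given by
\begin{equation}
f\big(j+\tfrac12\big)=\prod_{k=j+1}^{M-1}\frac{k-\delta}{k+\delta},\qquad 0\le j\le M-1
\end{equation}
For small $\delta$ it is close to the sign of $S^z$. The observable of interest is
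\begin{equation}
F=W^\dagger f(S^z)\,W,\qquad -1\le F\le1
\end{equation}
We also need the numbers $\varphi_j=f(|j|-\frac12)/(|j|-\delta)$, for $|j|\le M$. They satisfy
\begin{equation}
\label{phi}
f\big(j\pm\tfrac12\big)=(j\pm\delta)\varphi_j,\qquad \varphi_j\ge\varphi_M\ge 1/M
\end{equation}

\subsection{The evolution equation}

Decompose $W'\psi$ according to the states of the auxiliary spin and of site 1:
\begin{equation}
\label{blocks}
W'\psi=\sum_{j=-M}^{M}\Big(|j-\tfrac12,\up\rangle\otimes\chi_j^\up+|j+\tfrac12,\dn\rangle\otimes\chi_j^\dn\Big),
\qquad \chi_{-M}^\up=\chi_M^\dn=0
\end{equation}
In block $j$, the auxiliary spin and site 1 together hold $M+j$ particles. The operator $\Lambda_1$ preserves each block. In Appendix~\ref{app:id} we derive the exact identity
\begin{equation}
\label{id}
\langle\cL F\rangle_\psi=\frac{4\delta b}{K}\sum_j\left[\frac{\ell\varphi_j}{K}\,Q_j+\Gamma(M-j-1)\,\varphi_{j+1}\|\chi_j^\dn\|^2\right]
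\end{equation}
where
\begin{equation}
Q_j=\big\|\sqrt{M-j}\,\chi_j^\up+\ii\Gamma b\sqrt{M+j}\,\chi_j^\dn\big\|^2
\end{equation}
The last term of \eqref{id} is absent for $j=M$. Every term is non-negative, so the average of $F$ can only increase.

{\it From here to the end of section~\ref{sec:upper}, time is measured in units of $\Gamma$.} The jump rate becomes $2\Gamma^2\|\sigma_1^+\psi\|^2$. For a normalized state we write
\begin{equation}
\Phi=1-\langle F\rangle,\qquad \cD=\Gamma\langle\cL F\rangle,\qquad Z=\|W\psi\|^2
\end{equation}
with subscripts $M,\delta$ when needed. Along a trajectory, $\Phi$ is a supermartingale with values in $[0,2]$ and drift $-\cD$. Hence, starting from any state at any time $t$,
\begin{equation}
\label{budget}
\E_t\int_t^\infty\cD\,ds\le2,\qquad
\Prob_t\Big[\sup_{s\ge t}\Phi(s)>\tfrac18\Big]\le8\,\Phi(t)
\end{equation}
The second relation is Doob's inequality, and the subscript $t$ denotes conditioning on the past. Below, $C$ stands for absolute constants and $C_\Gamma$ for constants that depend on $\Gamma$.

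\subsection{Consequences of the identity}

Let $M\ge m$. Then $K\le2b^2$ and $b\le5M/4$, so \eqref{phi} and \eqref{id} give
\begin{equation}
\cD\ge\frac{\delta}{M^2}\sum_j\Sigma_j,\qquad
\Sigma_j=\frac{Q_j}{2b^2}+\Gamma^2(M-j-1)\|\chi_j^\dn\|^2
\end{equation}

First we control the jump rate. For $2/M\le\epsilon\le1$ we claim that
\begin{equation*}
\Sigma_j\ge\frac{\epsilon\Gamma^2M}{4}\|\chi_j^\dn\|^2-\frac{\epsilon^2}{2M}\|\chi_j^\up\|^2
\end{equation*}
This is clear if $M-j-1\ge\epsilon M/2$. Otherwise $M-j<\epsilon M$ and $j>0$. Then $Q_j\ge\frac12\Gamma^2b^2M\|\chi_j^\dn\|^2-\epsilon M\|\chi_j^\up\|^2$, and the claim follows from $\Sigma_j\ge\epsilon Q_j/(2b^2)$. Since $\sum_j\|\chi_j^\dn\|^2=\|W'\sigma_1^+\psi\|^2\ge\|W\sigma_1^+\psi\|^2$, summation yields
\begin{equation}
\label{rate}
2\epsilon\,\Gamma^2\|W\sigma_1^+\psi\|^2\le\frac{8M}{\delta}\,\cD+\frac{4\epsilon^2}{M^2}
\end{equation}
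The left-hand side is $\epsilon$ times the jump rate times the value of $Z$ after the jump.

Next we control the weight $Z_-$ of the blocks $j\le0$ in \eqref{blocks}. In these blocks $M-j-1\ge M/2$. Using $\Gamma b\ge1$, we get $\Sigma_j\ge M\|\chi_j^\dn\|^2/(2b^2)$. Also $M\|\chi_j^\up\|^2\le2Q_j+2\Gamma^2b^2M\|\chi_j^\dn\|^2\le4b^2\Sigma_j$. Since $6b^2\le10M^2$,
\begin{equation}
\label{half}
Z_-\le\frac{10M^3}{\delta}\,\cD
\end{equation}
On the blocks $j\ge1$ we have $f\ge1-2\delta h_M$, where $h_M=1+\ln 2M$. Therefore $\langle F\rangle\ge Z-2\delta h_M-2Z_-$, and
\begin{equation}
\label{relax}
\Phi\le1-Z+2\delta h_M+\frac{20M^3}{\delta}\,\cD
\end{equation}

For $M=1$ a stronger inequality holds. In this case $f=\pm1$ and $\delta\varphi_0=1$, so
\begin{equation*}
\cD=\frac{4b}{K}\Big[\Gamma^2\|\chi_{-1}^\dn\|^2+\frac{Q_0}{K}\Big],\qquad
\Phi=1-Z+2\|\chi_{-1}^\dn\|^2+\frac2K\|u\chi_0^\up+\chi_0^\dn\|^2
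\end{equation*}
Writing $u\chi_0^\up+\chi_0^\dn=-\ii\ell(\chi_0^\up+\ii\Gamma b\chi_0^\dn)+\delta(\chi_0^\up-\chi_0^\dn)$, we obtain
\begin{equation}
\label{relax1}
\Phi\le1-Z+8\delta^2+C_\Gamma\cD\qquad(M=1)
\end{equation}

\subsection{The weight $Z$}

To use these inequalities we must know that $Z$ is not small. Extend the chain by empty sites $x\le0$. On the infinite line the Bethe states are complete \cite{BT}. They are labeled by collections of strings, that is, bound states of $n$ particles with a real rapidity $\lambda$. With $\nu=\lambda+\ell$, define the commuting observables
\begin{equation}
\label{q}
q_M=\sum_{\rm strings}\ \sum_a\frac{a}{a^2+\nu^2},\qquad
\kappa_M=\sum_{\rm strings}\frac{Mn}{M^2+n^2+\nu^2}
\end{equation}
where $a$ runs in unit steps from $\frac12(|2M-1-n|+1)$ to $M+\frac n2-1$. The sum over $a$ is the familiar kernel of the quasi-local charges \cite{IQDB}.

Let $\cA$ be the transfer matrix $\langle\Downarrow\!|\cdots\Lambda_{-1}\Lambda_0\Lambda_1\cdots|\!\Downarrow\rangle$. In Appendix~\ref{app:line} we show that $\cA^\dagger\cA$ is a function of the string variables, and that
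\begin{equation}
\label{ZA}
(1-2\delta h_M)\,Z\le\|\cA\psi\|^2\le Z,\qquad
1-4\delta q_M\le\cA^\dagger\cA\le e^{-\delta q_M}
\end{equation}
Let a bar denote the average over the integers $M'\in[M,2M)$. The same appendix gives, with an absolute constant $C_0\ge1$,
\begin{equation}
\label{kernel}
q_M\ge\tfrac14\kappa_M,\qquad \overline{q_{M'}}\le C_0\kappa_M
\end{equation}
Directly from \eqref{q}, the ratio $\kappa_M/M$ decreases with $M$. In a state with $\cN$ particles we also have $\kappa_M\le\cN/M$ and $q_1\le2\cN$, and $q_M\le2$ if $\cN\le M$.

\section{Lower bound on the growth}
\label{sec:lower}

Take $M\ge m$ and $\delta=1/16$. While $\cN\le M$, only the blocks $j\le0$ occur in \eqref{blocks}. Thus $Z_-\ge Z\ge1-8\delta=1/2$ by \eqref{ZA}, and \eqref{half} gives $\cD\ge1/(320M^3)$. The first relation in \eqref{budget} now implies
\begin{equation}
\frac{t}{320M^3}\,\Prob[\cN(t)\le M]\le2
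\end{equation}
This is \eqref{low} in the rescaled time. Choosing $M=\lfloor(t/2560)^{1/3}\rfloor$ we find $N(t)\ge\frac34(M+1)\ge t^{1/3}/20$, which is the first inequality in \eqref{main}.

\section{Upper bound on the growth}
\label{sec:upper}

The argument has three parts. We first show that a small value of one $\Phi$ limits all later injections. We then apply this with $M=1$ to get a diffusive bound. Finally we show that the coefficient of $\sqrt t$ can be reduced repeatedly, which lowers the exponent.

\subsection{Counting the injections}

Fix a pair $(M_0,\delta_0)$ with $\delta_0h_{M_0}\le1/16$, and call $y=1/(\delta_0M_0)$ its {\it level}. The level will play the role of a bound on $\cN^2/t$. Call a state {\it good} if $\Phi_{M_0,\delta_0}\le1/8$.

In a good state $Z\ge\langle F\rangle\ge7/8$, so \eqref{ZA} gives $\langle1-e^{-\delta_0q_{M_0}}\rangle\le1/4$. For $M\ge M_0$ put $\delta=1/(16C_0yM)$. By \eqref{ZA} and \eqref{kernel},
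\begin{equation*}
\overline{1-\cA_{M',\delta}^\dagger\cA_{M',\delta}}\le\min\Big(1,\frac{\kappa_M}{4yM}\Big)
\le\min(1,\delta_0q_{M_0})\le2\big(1-e^{-\delta_0q_{M_0}}\big)
\end{equation*}
Hence $\overline{Z_{M',\delta}}\ge1/2$ in every good state.

Start from any state at time $t$, and let $G(s)$ be the number of jumps in $(t,s]$ that land in a good state. Let $M\ge\max(M_0,m)$, and let $\epsilon(r)$ be a deterministic function with values in $[2/M,1]$. We average \eqref{rate} over $M'$, integrate in time and use \eqref{budget}. The result is
\begin{equation}
\label{count}
\E_t\int_t^s\epsilon\,dG\le CyM^2+\frac{8}{M^2}\int_t^s\epsilon(r)^2\,dr
\end{equation}
The choice $\epsilon=1$, $M=\lceil(s/y)^{1/4}\rceil$ gives
\begin{equation}
\label{diff}
\E_t\,G(s)\le C\sqrt{ys}\qquad\text{if}\quad (s/y)^{1/4}\ge\max(M_0,m)
\end{equation}

This bound cannot be saturated for long. For every $0<\gamma<1$ there is a number $B=B(\gamma)$ with the following property. If $M_0\le(t/y)^{1/4}$ and $M_0$ is large enough in terms of $\gamma$ and $m$, then
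\begin{equation}
\label{gain}
\E_t\,G(s)\le\gamma\sqrt{ys}\qquad\text{for some } s\in[t/\gamma^2,Bt]
\end{equation}
Suppose the contrary. Apply \eqref{count} on $[t,Bt]$ with $M=\lceil(t/y)^{1/4}\rceil$ and $\epsilon(r)=(\gamma/32)\sqrt{t/r}$. Integrating the left-hand side by parts and dividing by $\sqrt{yt}$, we get
\begin{equation*}
\frac{\gamma^2}{64}\ln(\gamma^2B)\le C+\frac{\gamma^2}{128}\ln B
\end{equation*}
This is false when $B$ is large, which proves \eqref{gain}.

\subsection{A diffusive bound}

We show that for all sufficiently large $t$ and all $\omega\ge1$,
\begin{equation}
\label{tail}
\Prob[\cN(t)\ge\omega\sqrt t\,]\le C_\Gamma\,\omega^{-4/3}
\end{equation}
The jump rate is at most $2\Gamma^2$, so $\cN(t)$ is dominated by a Poisson variable of mean $2\Gamma^2t$. This settles the range $\omega>12\Gamma^2\sqrt t$. We may also assume that $\omega$ is large.

Take $M_0=1$ and $\delta_0=1/y$ with $y=\omega^{3/2}$. Inequality \eqref{relax1}, together with $1-Z\le8\delta_0\cN$, gives
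\begin{equation*}
\frac{d}{dr}\,\E\Phi(r)\le-\frac{1}{C_\Gamma}\Big[\E\Phi(r)-16\delta_0\Gamma^2r-8\delta_0^2\Big]
\end{equation*}
At a time $t_y=C_\Gamma\ln y$ we therefore have $\E\Phi\le C_\Gamma y^{-1}\ln y$. By \eqref{budget}, all later states are good, except with probability $C_\Gamma y^{-1}\ln y$. When they are, $\cN(t)\le\cN(t_y)+G(t)$, with $G$ counted from $t_y$.

The second moment of the Poisson law shows that $\cN(t_y)\ge\omega\sqrt t/2$ has probability at most $C_\Gamma\omega^{-2}\ln^2\omega$. Since $y\le C_\Gamma t^{3/4}$, the bound \eqref{diff} applies, and it holds from any starting state. Thus the probability of $\lceil2C\sqrt{yt}\,\rceil$ further good jumps before time $t$ is always at most $1/2$. By the Markov property, $\Prob[G(t)\ge\omega\sqrt t/2]$ decays exponentially in $\omega/\sqrt y=\omega^{1/4}$. Adding the three contributions proves \eqref{tail}.

\subsection{Lowering the exponent}

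We now iterate the gain \eqref{gain}, in the spirit of self-improving inequalities \cite{Gehring}. Two absolute constants, a small $\eta$ and then $0<\beta\le1/100$, will be chosen below. The final time $T$ is taken large in terms of $\eta$, $\beta$ and $\Gamma$.

Let $y$ range over the powers of 2 in $[T^{-\beta},2T^\beta]$. For $\sqrt T\le t\le T$ define
\begin{equation}
\Psi_y(t)=\min\Big\{1,\ \Phi_{M,1/(yM)}(t):\ T^{1/10}\le M\le(t/y)^{1/4}\Big\},\qquad
\Theta(t)=\sum_yy^{1/4}\,\Psi_y(t)
\end{equation}
All pairs that occur have level $y$ and satisfy $\delta h_M\le T^{-0.08}$. Each $\Psi_y$ is a minimum of supermartingales over a set that grows with $t$. Hence $\Theta$ is a supermartingale.

\medskip\noindent{\it Few particles make $\Theta$ small.} Let $t\ge\sqrt T$, $2t\le s\le T$ and $T^{-2\beta}\le x\le T^\beta$. We claim that
\begin{equation}
\label{renew}
\E_t\big[\Theta(s);\ \cN(s)^2\le xs\big]\le Cx^{1/4}
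\end{equation}
It suffices to bound the same expectation of $\Psi_y$ by $C(x/y)^{1/3}$, since one can then use $\Psi_y\le1$ and sum two geometric series. We may assume $x/y\le4^{-12}$. Take $M=\lceil s^{1/4}x^{1/12}y^{-1/3}\rceil$. Every $M'\in[M,2M)$ is then allowed in $\Psi_y(s)$.

The process $\Phi_{M',1/(yM')}(r)\,{\bf 1}[\cN(r)^2\le xs]$ is a supermartingale. Its mean at time $s$ is therefore at most its mean averaged over $r\in[t,s]$. Insert \eqref{relax}, use \eqref{budget} and \eqref{ZA}, and average over $M'$ with \eqref{kernel}. We obtain
\begin{equation*}
\E_t\big[\Psi_y(s);\ \cN(s)^2\le xs\big]\le C\left(\frac{\sqrt{xs}}{yM^2}+T^{-0.08}+\frac{yM^4}{s}\right)\le C\Big(\frac xy\Big)^{1/3}
\end{equation*}
as required.

\medskip\noindent{\it A small $\Theta$ limits the future growth.} Define $X(t)$ by
\begin{equation}
X^{1/4}=\Theta/\eta+(\cN^2/t)^{1/4}+T^{-\beta/4}
\end{equation}
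so that $\cN(t)\le\sqrt{Xt}$ and $\Psi_y(t)\le\eta(X/y)^{1/4}$. Suppose that $X=X(t)\le T^\beta$. Then, for $t\le s\le T$ and $4X\le z\le T^\beta$,
\begin{equation}
\label{future}
\Prob_t[\cN(s)^2>zs]\le C\,(X/z)^{1/6}
\end{equation}
To see this, choose $y$ between $X^{1/3}z^{2/3}$ and twice that value, and let $(M_0,\delta_0)$ realize the minimum in $\Psi_y(t)$. By \eqref{budget}, some later state fails to be good with probability at most $8\eta(X/z)^{1/6}$. Otherwise $\cN(s)\le\frac12\sqrt{zs}+G(s)$. By \eqref{diff}, the probability that $G(s)>\frac12\sqrt{zs}$ is at most $C\sqrt{y/z}$, and \eqref{future} follows.

\medskip\noindent{\it One step of the iteration.} Set $\gamma=\eta^5$ and $B=B(\gamma)$. Suppose that $X=X(t)\le T^\beta$ and $Bt\le T$. Choose $y\in[X,2X]$, so that $\Psi_y(t)\le\eta$, and let $(M_0,\delta_0)$ realize this minimum. Let $s$ be the first time for which \eqref{gain} holds; it is determined by the state at time $t$. Except with probability $9\eta$, all later states are good and $G(s)\le\gamma\sqrt{ys}/\eta$. Since $t\le\gamma^2s$, the event
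\begin{equation*}
\mathcal E=\{\cN(s)^2\le9\eta^8Xs\}
\end{equation*}
has conditional probability at least $1-9\eta$.

Put $\xi=\min(X,T^\beta)^{1/8}$ and $\zeta=\min(\cN(s)^2/s,T^\beta)$. Then
\begin{equation}
\label{xi}
\xi(s)\le\big(\Theta(s)/\eta\big)^{1/2}+\zeta^{1/8}+T^{-\beta/8}
\end{equation}
On $\mathcal E$, the first two terms contribute at most $C\eta^{1/2}X^{1/8}$ to the mean, by \eqref{renew} with $x=9\eta^8X$. On the complement we use $\E_t\Theta(s)\le\eta X^{1/4}$ and $\E_t\,\zeta^{1/7}\le CX^{1/7}$, the latter from \eqref{future}. H\"older's inequality bounds the two contributions by $3\eta^{1/2}X^{1/8}$ and $C\eta^{1/8}X^{1/8}$. All these constants are absolute, so we can fix $\eta$ such that
\begin{equation}
\label{step}
\E_t\,\xi(s)\le\tfrac12\,\xi(t)+T^{-\beta/8}
\end{equation}
This also fixes $B$. We now set $\beta=\min\{1/100,\,1/(2\log_2B)\}$.

\medskip\noindent{\it Conclusion.} Start at $t_0=2\sqrt T$ and repeat the step $I=\lfloor\log_B(\sqrt T/2)\rfloor$ times, stopping if $X$ exceeds $T^\beta$. The successive times $t_i$ do not exceed $T$. Let $\xi_i=\xi(t_i)$, with $\xi_i=0$ if the procedure stopped before step $i$. Equations \eqref{tail} and \eqref{renew}, with $\omega^2=x=T^{\beta/2}$, give $\E\xi_0\le C_\Gamma T^{\beta/16}$. Then \eqref{step} yields
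\begin{equation*}
\E\xi_i\le C_\Gamma2^{-i}\,T^{\beta/16}+2T^{-\beta/8}
\end{equation*}
Stopping at step $i$ requires $\xi_i=T^{\beta/8}$, so the total probability of stopping is $O(T^{-\beta/16})$. Also $2^{-I}=O(T^{-\beta})$. Markov's inequality therefore gives $X(t_I)\le T^{-\beta/2}$, except with probability $O(T^{-\beta/16})$. Applying \eqref{future} with $s=T$ and $z=T^{-\beta/4}$, we arrive at
\begin{equation}
\label{final}
\Prob\big[\cN(T)>T^{1/2-\beta/8}\big]\le C_\Gamma T^{-\beta/24}
\end{equation}

By \eqref{tail}, the moment of order $5/4$ of $\cN(T)/\sqrt T$ is bounded. H\"older's inequality and \eqref{final} thus give $N(T)\le C_\Gamma T^{1/2-\beta/120}$. This proves the upper bound in \eqref{main} with $\alpha=\beta/200$, also in the original time unit. The almost sure statement follows from \eqref{final} by the Borel--Cantelli lemma along $T=2^k$, because $\cN$ is non-decreasing.

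\section{Discussion}
\label{disc}\label{sec:disc}

The bounds \eqref{main} exclude both ballistic and diffusive filling. The $\sqrt t$ regime observed in \cite{GPA} must therefore be a crossover or a finite-size effect. Our proof does not locate the time at which it ends.

Boundary bound states suggest what the exact law should be. Let $g_k$ be the number of empty sites immediately to the left of the $k$th particle. The isotropic version of the states found in \cite{Buca} is
\begin{equation}
\label{bound}
\psi_n(g_1,\ldots,g_n)=\prod_{k=1}^n\left(\frac{k-1+\ii\ell}{n+\ii\ell}\right)^{g_k}
\end{equation}
Substitution shows that $\psi_n$ is an eigenvector of $H-\ii\Gamma(1-n_1)$ with eigenvalue $1/(n+\ii\ell)$. In this state the mean waiting time for the next injection is exactly $(1+\Gamma^2n^2)/(2\Gamma)$. If the system simply climbed from each $\psi_n$ to the next, summing these times would give
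\begin{equation}
\label{conj}
N(t)\simeq\left(\frac{6t}{\Gamma}\right)^{1/3}
\end{equation}
We conjecture that \eqref{conj} holds. Its dependence on $t$ and $\Gamma$ agrees with our lower bound, and the decrease with $\Gamma$ would be the interacting counterpart of the Zeno effect in \cite{KMS}. The argument is only heuristic, because an injection can also emit particles into the bulk. A proof would have to show that these form a vanishing fraction of the total.

The identity \eqref{id} uses the fact that the auxiliary spin meets the source last. It does not cover a source in the interior of the chain, which is the geometry of \cite{KMS}, and that case remains open. It would also be interesting to find a trigonometric version of \eqref{id}, which might lead to a proof of the logarithmic growth seen in \cite{Buca} for $\Delta>1$.

\appendix

\section{Derivation of the identity \eqref{id}}
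\label{app:id}

The exchange $P_{x,x+1}$ commutes with $R_x+R_{x+1}$, and the spin algebra gives $[P_{x,x+1},R_xR_{x+1}]=R_x-R_{x+1}$. These imply Sutherland's relation \cite{Sutherland},
\begin{equation*}
[1-P_{x,x+1},\Lambda_x\Lambda_{x+1}]=\frac{\Lambda_{x+1}-\Lambda_x}{u+M}
\end{equation*}
The sum over $x$ telescopes. Writing $R=R_1$, we get
\begin{equation}
HW-WH=\frac{W'-W}{u+M}=\frac{M-R}{(u+M)^2}\,W'
\end{equation}
This holds on finitely supported states, and by continuity in every sector of fixed particle number.

Since $W'$ does not act on site 1, we have $F=W'^\dagger YW'$ and $\cL F=W'^\dagger(Y_H+Y_\Gamma)W'$, where
\begin{align*}
Y&=K^{-1}(\bar u+R)f(u+R)\\
Y_H&=\ii K^{-2}(\bar u+M)(\bar u+R)f(M-R)+{\rm h.c.}\\
Y_\Gamma&=\Gamma\big(2\sigma_1^-Y\sigma_1^+-\{1-n_1,Y\}\big)
\end{align*}
All three operators are block diagonal. In block $j$, use Pauli matrices $\tau$ in the basis $(\up,\dn)$ of \eqref{blocks} and put $r=\sqrt{M^2-j^2}$. Then
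\begin{equation*}
R=j\tau^z+r\tau^x,\qquad f=\varphi_j(j-\delta\tau^z)
\end{equation*}
In the end blocks $r=0$, and the missing component decouples. Matrix multiplication gives
\begin{equation*}
\ii[R,f]=-2\delta\varphi_jr\tau^y,\quad \{R,f\}=2j\varphi_j(R-\delta),\quad
RfR=\varphi_j(jM^2-2\delta jR+\delta M^2\tau^z)
\end{equation*}
Therefore
\begin{align}
KY&=\varphi_j\big[j(M^2+\ell^2-\delta^2)+\delta(M^2-\ell^2-\delta^2)\tau^z+2\delta\ell r\tau^y\big]\label{Y}\\
K^2Y_H&=-2M\ell(M+2\delta)f+2\ell RfR+\ii(b^2-\ell^2)[R,f]+2\delta\ell\{R,f\}\nonumber\\
&=\delta\varphi_j\big[4\ell b(M\tau^z-j)-2r(b^2-\ell^2)\tau^y\big]\label{YH}
\end{align}
The $\up\up$ entry of $Y_\Gamma$ vanishes, and its off-diagonal part is $-\Gamma$ times that of $Y$. By \eqref{Y} and the relation $(j+1-\delta)\varphi_{j+1}=(j+\delta)\varphi_j$, its $\dn\dn$ entry is
\begin{equation*}
2\Gamma\big(Y^{(j+1)}_{\up\up}-Y^{(j)}_{\dn\dn}\big)=\frac{4\delta b\Gamma}{K}(M-\delta)(\varphi_j+\varphi_{j+1})
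\end{equation*}
Adding \eqref{YH}, and using the same relation together with $\Gamma\ell=1$, we find
\begin{equation*}
Y_H+Y_\Gamma=\frac{4\delta b}{K}\left[\frac{\ell\varphi_j}{K}
\begin{pmatrix}M-j&\ii\Gamma br\\-\ii\Gamma br&\Gamma^2b^2(M+j)\end{pmatrix}
+\Gamma(M-j-1)\varphi_{j+1}\begin{pmatrix}0&0\\0&1\end{pmatrix}\right]
\end{equation*}
The first matrix has rank one and its quadratic form is $Q_j$. This is \eqref{id}.

\section{The transfer matrix on the infinite line}
\label{app:line}

To compare $\cA$ with $W$, let the auxiliary spin enter the empty region $x\le0$ carrying $M+j$ particles. At each site it passes with amplitude $(u-j)/(u+M)$, or deposits a particle with amplitude $r/(u+M)$. Different outcomes are orthogonal. Summing over the position of the next deposit gives the weight
\begin{equation*}
\frac{r^2}{K-|u-j|^2}=\frac{M-j}{M-j+2\delta}
\end{equation*}
The product of these weights over all deposits lies between $1-2\delta h_M$ and 1. Different initial loads leave different numbers of particles behind, so they do not interfere. This proves the first part of \eqref{ZA}.

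For the second part we use three known results.
\begin{enumerate}
\item Completeness \cite{BT}; see also \cite{BCPS}. The $\cN$-particle space on $\mathbb Z$ is unitarily equivalent to an $L^2$ space over collections of strings $(n,\lambda)$ whose sizes add up to $\cN$. The kernel of the transform is the Bethe wave function, which is bounded in the positions. A string consists of the rapidities $v=\ii\lambda+\frac{n+1}2-k$ with $k=1,\ldots,n$. The plane wave of rapidity $v$ is $z^x$, with $z=(v+\frac12)/(v-\frac12)$.
\item The six-vertex eigenvalue \cite{Lieb,BCG}. For $M=1$, the operator $\cA_1(u)$ multiplies a Bethe function by $\prod_v(u-v-\frac12)/(u-v+\frac12)$, provided $|uz/(u+1)|<1$ for all $z$.
\item Fusion \cite{KRS}. For ${\rm Re}\,u>M$, we have $\cA_M(u)=\prod_{|k|<M}\cA_1(u+k)$.
\end{enumerate}
The condition in the second item holds for small $u$. The kernel of $\cA_1(u)$ is absolutely summable and analytic for ${\rm Re}\,u>-1/2$, so on string states the formula extends to that half-plane. The product in the third item then telescopes, and each string contributes
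\begin{equation}
\prod_a\frac{u-\ii\lambda-a}{u-\ii\lambda+a}
\end{equation}
to the eigenvalue of $\cA_M(u)$, with $a$ as in \eqref{q}. By analyticity this remains true for ${\rm Re}\,u>0$. At $u=\delta-\ii\ell$, each factor has squared modulus $1-4a\delta/[(a+\delta)^2+\nu^2]$. Since $\delta\le\frac12\le a$, the subtracted term lies between $\delta$ and $4\delta$ times $a/(a^2+\nu^2)$. The second part of \eqref{ZA} follows.

It remains to check \eqref{kernel} for a single string. There are $\min(n,2M-1)$ values of $a$. They add up to $n(M-\frac12)$, and each is at most $M+n$. This gives $q_M\ge\kappa_M/4$.

Now let $M\le M'<2M$. If $n<M$, or $n>8M$, or $|\nu|>M$, every $a$ in $q_{M'}$ satisfies $a^2+\nu^2\ge(M^2+n^2+\nu^2)/66$. Then $q_{M'}\le132\,\kappa_M$. In the remaining case $\kappa_M\ge1/66$, while
\begin{equation*}
q_{M'}\le\sum_a\frac1a\le2+\ln\Big(1+\frac{8M}{d+1}\Big),\qquad d=|2M'-1-n|
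\end{equation*}
Each value of $d$ occurs at most twice as $M'$ varies. The average of the right-hand side over $M'$ is therefore bounded by an absolute constant, which completes the proof of \eqref{kernel}.

\end{document}
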